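\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{Def}{Definition}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Gaussian equivalence for functional Poisson regression\\ with an arbitrary dictionary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Methods designed for Gaussian noise are often applied to counts after a variance-stabilizing transform, a practice that is justified when the counts are large. We show that Poisson regression can be statistically equivalent to homoscedastic Gaussian regression however small the individual counts are. The Le Cam distance between the two models is bounded, up to a logarithmic factor, by the factorization norm $\gamma_2$ of the set of centered log-intensities. This bound is non-asymptotic, holds for every design and every dictionary, and cannot be improved in general beyond the logarithmic factor. It yields asymptotic equivalence for dictionaries of size up to about the square root of the total count, for balls of reproducing kernel Hilbert spaces, and for Sobolev balls in dimension $d$ exactly when the smoothness exceeds $d/2$. As an application, Nussbaum's equivalence between density estimation and Gaussian white noise is extended to every dimension. The proof interpolates between Bayes risks and uses no partition of the design space.

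\section*{Introduction}

In functional Poisson regression one observes independent counts
\begin{equation}\label{model}
Y_i\sim \mathrm{Poisson}\big(\tau f(X_i)\big),\qquad i=1,\ldots,n,\tag{P}
\end{equation}
at known points $X_i$, where $\tau>0$ is a known exposure and $\log f$ is expanded on a dictionary of functions. Since the variance of $Y_i$ depends on $f$, tuning rules derived for Gaussian noise do not carry over. One remedy is to stabilize the variance, pointwise \cite{anscombe} or in the Haar basis \cite{FN}, and to proceed as if the data were
\begin{equation}\label{gauss}
Z_i=2\sqrt{\tau f(X_i)}+\xi_i,\qquad \xi_i\ \text{i.i.d. } \mathcal N(0,1).\tag{G}
\end{equation}
These transforms deteriorate at low counts. This led Ivanoff, Picard and Rivoirard \cite{IPR} to calibrate the Lasso and the group-Lasso directly in the Poisson model. Other procedures have also been analyzed one at a time, see for instance \cite{BC,LR}. A more basic question lies behind these works. At low counts, does \eqref{model} really differ from \eqref{gauss}, or is it only the usual transforms that fail?

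The Le Cam distance makes this question precise, and the answer is well understood on an interval. Nussbaum \cite{Nus} proved that density estimation, Poisson intensity estimation and Gaussian white noise are asymptotically equivalent over H\"older balls of smoothness $s>1/2$, for densities bounded away from zero. Grama and Nussbaum \cite{GN} did the same for generalized linear regression, including \eqref{model}. Brown and Zhang \cite{BZ} showed that equivalence fails at $s=1/2$. Explicit mappings were given in \cite{BCLZ}, sharp rates in \cite{RSH}, and a bound for multinomial experiments in \cite{Carter}.

These results rely on recursive splitting into cells, in the manner of the Hungarian construction \cite{KMT}, and hence on piecewise constant approximation. Such approximation does not benefit from smoothness above one, whereas the natural threshold in dimension $d$ is $d/2$. Rei\ss{} \cite{Reiss} reached this threshold when comparing Gaussian regression with white noise, using isometries that are specific to Gaussian errors. For counts, we are not aware of a result that reaches it when $d\geq2$, nor of one that covers general dictionaries.

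Our first contribution is a bound on the Le Cam distance between \eqref{model} and \eqref{gauss} for an arbitrary set of intensities (Theorem~\ref{main}). If the log-intensities are of the form $g_0+\sum_j\beta_j\p_j$ with $\sum_j\beta_j^2\leq1$, the distance is at most
$$\max_i\Big(\sum_j\p_j^2(X_i)\Big)^{1/2}$$
up to a logarithmic factor. Nothing is assumed on the design, on the correlations between the $\p_j$'s, or on the level of the counts. Proposition~\ref{lower} shows that this order is attained.

Our second contribution is to deduce equivalence over large function classes (Theorem~\ref{global}). For Sobolev balls on a regular grid in $[0,1]^d$, the distance is at most $N^{-(2s-d)/(4s+2d)}$ up to a logarithmic factor, where $N=\tau n$. When $s\leq d/2$ it does not tend to zero. Apart from the logarithm, only the total count matters: almost all the $Y_i$'s may be zero. The equivalence of density estimation and white noise follows in every dimension for $s>d/2$.

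The proof replaces Poisson data by Gaussian data little by little, as in Lindeberg's method, and follows the Bayes risk along the way. The Gaussian data already produced serve as a smoothing device, as in high-dimensional central limit theorems \cite{Zhai,EMZ}. Such a theorem would not suffice here, because the relevant statistics have too many coordinates to be close to Gaussian in total variation. The main new step is to differentiate the Bayes risk along spectral blocks, from coarse to fine, so that each error term is weighted by the small signal carried by its finest block. This ordering takes over the role of the dyadic tree in \cite{KMT,Nus,BCLZ}.

Section~\ref{sec:def} sets out the two models and the norm $\gamma_2$. Section~\ref{sec:main} contains the main bound and Section~\ref{sec:global} its consequences for function classes. Section~\ref{sec:app} treats point processes and densities. All proofs are gathered in Section~\ref{sec:proofs}.

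\section{Le Cam distance for Poisson regression and dictionary approach}\label{sec:def}

Let $\cF\subset(0,\infty)^n$ be a set of mean vectors. For $t>0$, the experiments $\cP_t$ and $\cG_t$ consist in observing, respectively, independent variables
$$Y_i\sim\mathrm{Poisson}(t\mu_i)\qquad\text{and}\qquad Z_i\sim\mathcal N(2\sqrt{t\mu_i},1),\qquad \mu\in\cF .$$
Operations on vectors are coordinatewise, $\|\cdot\|$ is the Euclidean norm, and $(e_i)$ is the canonical basis. The letters $C,c$ denote positive constants, which are absolute unless stated otherwise.

\subsection{The Le Cam distance}
A \emph{decision problem} is given by a finitely supported prior on the parameter $\theta$, a finite set of decisions $q$, and a reward $R(\theta,q)\in[0,1]$. Its \emph{value} $V(\cE)$ in an experiment $\cE$ is the largest expected reward that a decision rule can achieve.

\begin{Def}
The Le Cam distance between two experiments with the same parameter set is $\Delta(\cE,\cE')=\sup|V(\cE)-V(\cE')|$, where the supremum runs over all decision problems. We write $\Delta(\cF)=\Delta(\cP_1,\cG_1)$.
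\end{Def}

By Le Cam's randomization criterion \cite{LC64,Tor}, there is a Markov kernel, not depending on $\mu$, that turns $(Y_i)$ into a vector whose law is within $\Delta(\cF)$ of that of $(Z_i)$ in total variation, for every $\mu\in\cF$. Another kernel does the converse. Thus any guarantee that holds with probability $1-\alpha$ for a Gaussian procedure holds with probability $1-\alpha-\Delta(\cF)$ for a Poisson one. This applies to oracle inequalities, tests and confidence sets alike, and lower bounds transfer as well.

\subsection{The factorization norm}
\begin{Def}
For $H\subset\R^n$, $\gamma_2(H)$ is the smallest $w$ for which there are vectors $k_1,\ldots,k_n$ and $(a_h)_{h\in H}$ in a Hilbert space such that
$$h_i=\ps{a_h}{k_i},\qquad\|a_h\|\leq1,\qquad\|k_i\|\leq w .$$
\end{Def}
This is the classical norm of factorization through a Hilbert space, see \cite{LMSS}. A dictionary provides such a factorization, with $a_h$ the vector of coefficients and $k_i=(\p_j(X_i))_j$.

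\section{Gaussian approximation using the factorization norm}\label{sec:main}

\subsection{The main bound}
\begin{thm}\label{main}
Let $\cF\subset(0,\infty)^n$, $\mu^0\in(0,\infty)^n$ and $w>0$ be such that
$$\gamma_2\big(\{\log(\mu/\mu^0):\ \mu\in\cF\}\big)\leq w .$$
Set $N=\sum_i\mu^0_i$ and $L=\log(2+n+N+1/w)$. Then
$$\Delta(\cF)\leq C\,w\,L^4 .$$
\end{thm}

No lower bound on the $\mu_i^0$'s is needed. The set $\cF$ is not a local neighborhood in the usual statistical sense: its squared Hellinger diameter can be of order $Nw^2$, so that its elements may be very easy to tell apart.

The theorem has two limitations. It proves that the Markov kernels exist, but gives no algorithm to compute them. It also says nothing about sparse models in which $\gamma_2$ is large, so calibrations specific to the Poisson model, such as those of \cite{IPR}, remain necessary there.

\subsection{Order of magnitude of $w$ for dictionary classes}
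Let $\log\mu_i=\log\mu_i^0+\sum_j\beta_j\p_j(X_i)$ for an arbitrary, possibly redundant, dictionary.

\paragraph{Ellipsoids.} If $\sum_j\beta_j^2/v_j\leq1$, one can take $w^2=\max_i\sum_jv_j\p_j^2(X_i)$.

\paragraph{Group-Lasso balls.} If $\sum_k\lambda_k\|\beta_{G_k}\|\leq1$ for a partition $(G_k)$ of the indices, then $\sum_k\lambda_k^2\|\beta_{G_k}\|^2\leq1$. One can therefore take $w^2=\max_i\sum_k(b_k^i/\lambda_k)^2$, where $(b_k^i)^2=\sum_{j\in G_k}\p_j^2(X_i)$ is the quantity that enters the weights of \cite{IPR}.

\subsection{Optimality of the bound}
\begin{Prop}\label{lower}
There is $c>0$ such that the following holds for all $n\geq1$ and $0<w\leq c$. With $\delta=w/\sqrt n$, the set $\cF=\{1-\delta,1+\delta\}^n$ satisfies
$$\gamma_2(\{\log\mu:\mu\in\cF\})\leq2w\qquad\text{and}\qquad\Delta(\cF)\geq cw .$$
\end{Prop}
The construction follows the idea of \cite{BZ}. It also shows that $\gamma_2$ cannot be replaced by the sup-norm radius, which here is of order $w/\sqrt n$.

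\section{Equivalence over function classes}\label{sec:global}

We now return to \eqref{model} and \eqref{gauss}, with $g=\log f$ ranging over a class $\cC$, and write $\Delta(\cC)$ for their distance. In this section $N=\tau n\geq2$ and $L=\log(n+N)$. We set $\|h\|_n^2=n^{-1}\sum_ih^2(X_i)$ and $\|h\|_\infty=\max_i|h(X_i)|$, and we identify functions with their values on the design when computing $\gamma_2$. A number $\e>0$ is called \emph{admissible} if $\cC$ contains an $\e$-net $\mathcal M$ for $\|\cdot\|_n$ such that
$$\log|\mathcal M|+\log N\leq N\e^2 .$$

\begin{thm}\label{global}
Assume that $\|g\|_\infty\leq A$ on $\cC$, and let $\e$ be admissible. There are constants $C_0,C$, depending only on $A$, such that
$$\Delta(\cC)\leq CL^4\Big(\frac1N+\sup_{g_0\in\cC}\gamma_2\big(\{g-g_0:\ g\in\cC,\ \|g-g_0\|_n\leq C_0\e\}\big)\Big).$$
\end{thm}

So $\gamma_2$ has to be small only on neighborhoods whose radius is the estimation error. In the corollaries below, constants depend on the parameters of the class, but not on $n$, $\tau$ or $p$.

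\subsection{Finite dictionaries}
\begin{Cor}\label{cor:finite}
Let $S$ be a space of functions of dimension $p$ on which $\|h\|_\infty^2\leq Kp\|h\|_n^2$, and let $\cC=\{g\in S:\|g\|_\infty\leq A\}$. Then
$$\Delta(\cC)\leq CL^{9/2}\,\frac{p}{\sqrt N}.$$
\end{Cor}
The condition holds for regular histograms, and for trigonometric polynomials and Haar wavelets on a regular grid. The order $p/\sqrt N$ is the one found in \cite{Carter} for multinomial experiments, which correspond to histograms.

\subsection{Hilbert balls}
Let $\HH$ be a Hilbert space of functions such that $\|g\|_\infty\leq A\|g\|_\HH$, and put
$$\omega(\e)=\sup\{\|h\|_\infty:\ \|h\|_\HH\leq1,\ \|h\|_n\leq\e\}.$$

\begin{Cor}\label{cor:hilbert}
Let $\cC$ be the unit ball of $\HH$. For every admissible $\e$,
$$\Delta(\cC)\leq CL^4\big(\omega(\e)+1/N\big),$$
and $\e=C(L/N)^{1/4}$ is always admissible.

Suppose moreover that the design lies in a metric space, that $|g(x)-g(y)|\leq A\|g\|_\HH\,\mathrm{dist}(x,y)^\alpha$ for some $\alpha>0$, and that each ball of radius $r\leq1$ centered at a design point contains at least $cnr^d$ design points. Then $\Delta(\cC)\leq CL^5N^{-\alpha/(4\alpha+2d)}$.
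\end{Cor}
Any H\"older exponent is enough. The result covers Gaussian and Mat\'ern kernels, kernels on manifolds, and spaces of mixed smoothness.

\subsection{Sobolev balls}
\begin{Cor}\label{cor:sobolev}
Let the $X_i$'s be the centers of the $n=m^d$ cubes of the regular partition of $[0,1]^d$. Let $\cC$ be the set of continuous functions $g$ with $\|g\|_{H^s}\leq A$ and $\sup|g|\leq A$.
\begin{itemize}
\item[(i)] If $s>d/2$, then for every $\tau$ with $N\geq 2$,
$$\Delta(\cC)\leq CL^4\,N^{-\frac{2s-d}{4s+2d}} .$$
\item[(ii)] If $0<s\leq d/2$ and $\tau=1$, then $\Delta(\cC)\geq c>0$ for all $n\geq2$.
\end{itemize}
\end{Cor}
A H\"older ball of smoothness $s$ is contained in a Sobolev ball of any smaller smoothness, so equivalence also holds over H\"older balls with $s>d/2$. For $d=1$, the exponent in (i) is the one obtained in \cite{RSH} for Poisson processes, where it is shown to be sharp.

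\section{Application to point processes and densities}\label{sec:app}
Let $s>d/2$, and let $f$ range over the functions on $[0,1]^d$ such that $\|\log f\|_{H^s}\leq A$. Consider the white noise model
\begin{equation}\label{wn}
dZ(x)=2\sqrt{f(x)}\,dx+N^{-1/2}dW(x),\qquad x\in[0,1]^d .
\end{equation}

\begin{Cor}\label{cor:density}
The Le Cam distance between \eqref{wn} and the observation of a Poisson process with intensity $Nf$ is at most $C(\log N)^4N^{-(2s-d)/(4s+2d)}$. If $f$ is further restricted to be a probability density, the distance between \eqref{wn} and the observation of $N$ i.i.d.\ variables with density $f$ tends to zero as $N\to\infty$.
\end{Cor}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminary lemmas}
We use the following standard facts. The distance $\Delta$ satisfies the triangle inequality and is unchanged by passing to a sufficient statistic. In particular $\cP_t\otimes\cP_{t'}$ is equivalent to $\cP_{t+t'}$, and likewise for $\cG$. For two experiments on the same sample space, $\Delta$ is at most the largest total variation distance between corresponding laws. Finally,
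\begin{equation}\label{tv}
\mathrm{TV}\big(\otimes_i\mathrm{Poisson}(\mu_i),\otimes_i\mathrm{Poisson}(\mu'_i)\big)\leq\|\sqrt\mu-\sqrt{\mu'}\|,\qquad
\mathrm{TV}\big(\mathcal N(u,I),\mathcal N(u',I)\big)\leq\tfrac12\|u-u'\| .
\end{equation}
By the definition of $\Delta$, we may restrict attention to finite parameter sets.

\begin{lem}\label{loc}
Let $\mathcal D,\cE,\cE'$ be experiments with the same finite parameter set. Let $\widehat\Theta$ be a set of parameters computed from the observation in $\mathcal D$, which contains the true parameter with probability at least $1-\alpha$. Assume that, whatever the value of $\widehat\Theta$, the restrictions of $\cE$ and $\cE'$ to $\widehat\Theta$ are at distance at most $\eta$. Then $\Delta(\mathcal D\otimes\cE,\mathcal D\otimes\cE')\leq\eta+\alpha$. In particular, $\Delta(\mathcal D\otimes\cE,\mathcal D\otimes\cE')\leq\Delta(\cE,\cE')$.
\end{lem}
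\begin{proof}
The value $V(\mathcal D\otimes\cE)$ is the expectation of $V(\cE)$ computed with the posterior from $\mathcal D$ as a prior. Setting the reward to zero outside $\widehat\Theta$ lowers both $V(\cE)$ and $V(\cE')$, each by at most the posterior mass of $\widehat\Theta^c$. The modified values differ by at most $\eta$, and this posterior mass has expectation at most $\alpha$.
\end{proof}

The next lemma is the perceptron covering bound, see \cite{Zhang}.
\begin{lem}\label{net}
Let $\|k_i\|\leq w$ for $i\leq n$, and let $r,\eta>0$. There is a set of at most $(2n+1)^{r^2w^2/\eta^2}$ vectors which contains, for each $b$ with $\|b\|\leq r$, a vector $b'$ such that $\max_i|\ps{b-b'}{k_i}|\leq\eta$.
\end{lem}
\begin{proof}
Start from $b'=0$. As long as $|\ps{b-b'}{k_i}|>\eta$ for some $i$, add $\pm\eta w^{-2}k_i$ to $b'$, with the sign of $\ps{b-b'}{k_i}$. Each step lowers $\|b-b'\|^2$ by at least $\eta^2/w^2$, so there are at most $r^2w^2/\eta^2$ steps.
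\end{proof}

\subsection{The interpolation lemma}
Let $\sigma\in(0,\infty)^n$, $\nu=\sigma^2$ and $|h|_4=(\sum_i\nu_ih_i^4)^{1/4}$. Let $P_1,\ldots,P_J$ be orthogonal projections of $\R^n$ with mutually orthogonal ranges. For $\zeta\in[0,1]$, set
$$P_{j,\zeta}=P_1+\cdots+P_{j-1}+\zeta P_j,\qquad \rho_j=\max_i\frac{\|P_{j,1}e_i\|}{\sigma_i}.$$
To each parameter $\theta$ in a finite set, attach a vector $u=u_\theta$ in the range of $P_{J,1}$, and put
$$h=u/\sigma,\qquad h^j=P_ju/\sigma,\qquad h^{j,\zeta}=P_{j,\zeta}u/\sigma .$$
In $\cP'_x$ one observes independent $Y_i\sim\mathrm{Poisson}(x\nu_ie^{h_i})$. In $\cG'_t$ one observes a vector with law $\mathcal N(tu,tI)$.

\begin{lem}\label{interp}
If $\rho_J\leq1$ and $|h_i^{j,\zeta}|\leq1$ for all $\theta,i,j,\zeta$, then
$$\Delta(\cP'_1\otimes\cG'_1,\cG'_2)\leq e\,\max_\theta\sum_{j=1}^J\Big(\rho_j\|P_ju\|+|h^j|_4\sum_{l\leq j}|h^l|_4\Big).$$
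\end{lem}

\begin{proof}
Fix a prior $\pi$ and a reward $R$. We bound the derivative of $\Phi(x)=V(\cP'_x\otimes\cG'_{2-x})$ on $[0,1]$. Throughout, $t=2-x\geq1$ and $\xi\sim\mathcal N(0,I)$.

\medskip\noindent\textbf{Step 1: the value function.}
Put $\kappa_i=P_{J,1}e_i/\sigma_i$, so that $\ps{u}{\kappa_i}=h_i$, and $\Lambda_\theta=\sum_i\nu_i(e^{h_i}-1)$. Define
$$U(x,t,z)=\max_q\sum_\theta\pi_\theta R(\theta,q)\exp\Big(\ps{u_\theta}{z}-\frac t2\|u_\theta\|^2-x\Lambda_\theta\Big),\qquad v(x,t,y)=\E\,U(x,t,y+\sqrt t\,\xi).$$
Taking likelihood ratios with respect to the law corresponding to $u=0$, we get
$$\Phi(x)=\E\,v(x,2-x,T_x),\qquad T_x=\sum_iN_i(x)\kappa_i,$$
where the $N_i$'s are independent Poisson processes with rates $\nu_i$.

The function $U$ is a maximum of finitely many exponential sums. Since $\Lambda_\theta$ depends only on $u_\theta$, two of these sums either coincide identically or, for each $(x,t)$, agree only on a Lebesgue-null set of $z$. Hence, for almost every $z$, $U$ can be differentiated by freezing a maximizer $q(z)=q_{x,t}(z)$. All derivatives grow at most exponentially. By dominated convergence, $v$ is continuously differentiable, and it is smooth in $y$ as a Gaussian convolution. Therefore
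\begin{equation}\label{dynkin}
\Phi'(x)=\E\,D(T_x),\qquad D(y)=\partial_xv-\partial_tv+\sum_i\nu_i\big(v(x,t,y+\kappa_i)-v(x,t,y)\big).
\end{equation}

\medskip\noindent\textbf{Step 2: derivatives.}
Fix $(x,t,y)$ and set
$$m_\theta(y)=\pi_\theta e^{\ps{u_\theta}{y}-x\Lambda_\theta},\qquad R_\theta=R\big(\theta,q(y+tu_\theta+\sqrt t\,\xi)\big)\in[0,1].$$
Differentiating $U$, and then absorbing the factor $\exp(\sqrt t\ps{u_\theta}{\xi}-t\|u_\theta\|^2/2)$ into a shift of $\xi$, we obtain
\begin{equation}\label{grad}
\nabla_yv=\sum_\theta m_\theta(y)\,\E[R_\theta]\,u_\theta,\qquad \partial_xv=-\sum_\theta m_\theta(y)\,\E[R_\theta]\,\Lambda_\theta .
\end{equation}
In the same way, $\partial_tv=\frac12\mathrm{div}\nabla_yv-\frac12\sum_\theta m_\theta(y)\E[R_\theta]\|u_\theta\|^2$. Since $\nabla_y\E[R_\theta]=\E[R_\theta\xi]/\sqrt t$, taking the divergence in \eqref{grad} gives
\begin{equation}\label{dt}
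\partial_tv=\sum_\theta m_\theta(y)\,\E\Big[R_\theta\,\frac{\ps{u_\theta}{\xi}}{2\sqrt t}\Big].
\end{equation}
For a vector $\kappa$, let $M(\kappa)=\exp(\ps\kappa\xi/\sqrt t-\|\kappa\|^2/2t)$. One more Gaussian shift in \eqref{grad} yields
\begin{equation}\label{shift}
\nabla_yv(x,t,y+\kappa)=\sum_\theta m_\theta(y)\,e^{\ps{u_\theta}{\kappa}}\,\E[R_\theta M(\kappa)]\,u_\theta ,
\end{equation}
where $R_\theta$ is the same random variable as before and does not depend on $\kappa$.

\medskip\noindent\textbf{Step 3: integration from coarse to fine.}
We go from $y$ to $y+\kappa_i$ along the polygonal path $y+\kappa_i^{j,\zeta}$, where $\kappa_i^{j,\zeta}=P_{j,\zeta}e_i/\sigma_i$. The velocity on the $j$th segment is $P_je_i/\sigma_i$, and its inner product with $u$ is $h_i^j$. By \eqref{dynkin}--\eqref{shift},
$$D(y)=\sum_\theta m_\theta(y)\,\E[R_\theta\,\Xi_\theta],\qquad
\Xi_\theta=\sum_j\int_0^1\sum_i\nu_ih_i^j\,e^{h_i^{j,\zeta}}M(\kappa_i^{j,\zeta})\,d\zeta-\Lambda_\theta-\frac{\ps u\xi}{2\sqrt t}.$$
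The last two terms can be written as integrals along the same path:
$$\Lambda_\theta=\sum_j\int_0^1\sum_i\nu_ih_i^je^{h_i^{j,\zeta}}d\zeta,\qquad
\frac u2=\sum_j\int_0^1\sum_i\nu_ih_i^j\kappa_i^{j,\zeta}\,d\zeta .$$
The second identity holds because $\sum_i\nu_ih_i^j\kappa_i^{j,\zeta}=P_{j,\zeta}P_ju=\zeta P_ju$. Thus $\Xi_\theta=\sum_j\int_0^1(\Xi'_{j,\zeta}+\Xi''_{j,\zeta})\,d\zeta$, with
\begin{align*}
\Xi'_{j,\zeta}&=t^{-1/2}\sum_i\nu_ih_i^j\big(e^{h_i^{j,\zeta}}-1\big)\ps{\kappa_i^{j,\zeta}}{\xi},\\
\Xi''_{j,\zeta}&=\sum_i\nu_ih_i^je^{h_i^{j,\zeta}}\Big(M(\kappa_i^{j,\zeta})-1-t^{-1/2}\ps{\kappa_i^{j,\zeta}}{\xi}\Big).
\end{align*}

\medskip\noindent\textbf{Step 4: second moments.}
As $P_{j,\zeta}$ is a contraction and $|e^z-1|\leq e|z|$ on $[-1,1]$,
$$\E(\Xi'_{j,\zeta})^2\leq\sum_i\nu_i(h_i^j)^2\big(e^{h_i^{j,\zeta}}-1\big)^2\leq e^2|h^j|_4^2\Big(\sum_{l\leq j}|h^l|_4\Big)^2 .$$
Next, let $\phi_i=h_i^je^{h_i^{j,\zeta}}$ and $\Gamma_{ii'}=\ps{\kappa_i^{j,\zeta}}{\kappa_{i'}^{j,\zeta}}/t$. Then $|\Gamma_{ii'}|\leq\rho_j^2\leq1$, and
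$$\E(\Xi''_{j,\zeta})^2=\sum_{i,i'}\nu_i\nu_{i'}\phi_i\phi_{i'}\big(e^{\Gamma_{ii'}}-1-\Gamma_{ii'}\big)
\leq\sum_{i,i'}\nu_i\nu_{i'}|\phi_i\phi_{i'}|\,\Gamma_{ii'}^2\leq\sum_i\nu_i\phi_i^2\sum_{i'}\nu_{i'}\Gamma_{ii'}^2 .$$
The inner sum equals $t^{-2}\|P_{j,\zeta}\kappa_i^{j,\zeta}\|^2\leq\rho_j^2$. Moreover $\sum_i\nu_i\phi_i^2\leq e^2\|P_ju\|^2$. Hence $\E(\Xi''_{j,\zeta})^2\leq e^2\rho_j^2\|P_ju\|^2$.

It follows that $\E|\Xi_\theta|$ is at most the bound announced in the lemma. Since $\Xi_\theta$ does not depend on $y$ and $\E\,m_\theta(T_x)=\pi_\theta$, the same bound holds for $|\Phi'(x)|$, and hence for $|\Phi(1)-\Phi(0)|$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume that $\cF$ is finite and that $w\leq1/5$.

\paragraph{Change of parametrization.}
If $\log(\mu_i/\mu_i^0)=\ps{a}{k_i}$, then
$$\sqrt{\mu_i/\mu_i^0}-1=\sum_{r\geq1}\Big\langle 2^{-r/2}a^{\otimes r},\ \frac{2^{-r/2}}{r!}k_i^{\otimes r}\Big\rangle .$$
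The two sequences of tensors have norms at most $1$ and $w$. After renaming them and projecting on the span of the $k_i$'s, we may assume that
\begin{equation}\label{param}
\sqrt\mu=\sigma^0+Ba,\qquad\|a\|\leq1,\qquad\|k_i\|\leq w,
\end{equation}
where $\sigma^0=\sqrt{\mu^0}$ and $B$ is the matrix with rows $\sigma_i^0k_i^T$. We take $a$ as the parameter. The main task is to prove
\begin{equation}\label{step}
\Delta(\cG_2\otimes\cP_1,\cG_3)\leq CwL^3 .
\end{equation}

\paragraph{Spectral blocks.}
Let $J=\max(1,\lceil\log_2N\rceil)\leq CL$ and $\lambda_j=2^{J-j+1}w^2$. For $j\leq J$, let $P_j$ and $\Pi_j$ be the spectral projections of $BB^T$ and $B^TB$ on $(\lambda_j,2\lambda_j]$. Let $P_{J+1}$ and $\Pi_{J+1}$ be those on $[0,2w^2]$. These intervals cover the spectrum, because the trace of $BB^T$ is at most $Nw^2$. We have $P_jB=B\Pi_j$. For $j\leq J$, we also have $P_{j,1}\preceq BB^T/\lambda_j$, so that
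\begin{equation}\label{blocks}
\|P_{j,1}e_i\|^2\leq\mu_i^0w^2/\lambda_j,\qquad\|P_jB\|_{\mathrm{op}}^2\leq2\lambda_j,\qquad\|P_{J+1}B\|_{\mathrm{op}}^2\leq2w^2 .
\end{equation}

\paragraph{A pilot estimator.}
From the observation $Z=2\sigma^0+2Ba+\xi$ in $\cG_1$, we build an estimator $\widehat a$, with values in the parameter set, such that with probability at least $1-w$,
\begin{equation}\label{pilot}
\sum_i\mu_i^0\ps{a-\widehat a}{\Pi_jk_i}^4\leq Cw^2L^2\qquad\text{for all }j\leq J .
\end{equation}
It is a multiscale version of the minimum distance estimator of \cite{Yat}. Write $\mu^0(S)=\sum_{i\in S}\mu_i^0$, and let $\delta$ range over $\{w2^{-l}:0\leq l\leq J\}$. For each $(j,\delta)$, apply Lemma~\ref{net} to the vectors $\Pi_jk_i$, with $r=2$ and $\eta=\delta/4$, and form the sets $\{i:\ps{b'}{\Pi_jk_i}>3\delta/4\}$. This gives a family $\mathcal S_{j,\delta}$ of at most $(2n+1)^{64w^2/\delta^2}$ sets. For every $b$ with $\|b\|\leq2$, it contains a set $S$ such that
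\begin{equation}\label{sandwich}
\{i:\ps b{\Pi_jk_i}>\delta\}\subset S\subset\{i:\ps b{\Pi_jk_i}>\delta/2\}.
\end{equation}
Put
$$\ell_\delta=64\frac{w^2}{\delta^2}\log(2n+1)+\log\frac{2J(J+1)}w\leq CL\frac{w^2}{\delta^2}.$$
Call a parameter $a'$ \emph{acceptable} if
$$\big|\ps{Z-2\sigma^0-2Ba'}{P_j(\sigma^01_S)}\big|\leq\sqrt{2\ell_\delta\,\mu^0(S)}\qquad\text{for all }j,\ \delta\text{ and }S\in\mathcal S_{j,\delta}.$$
Let $\widehat a$ be an acceptable parameter if there is one, and any parameter otherwise. Since $\|P_j(\sigma^01_S)\|^2\leq\mu^0(S)$, the Gaussian tail bound and a union bound show that the true $a$ is acceptable with probability at least $1-w$.

On this event, let $b=\pm(a-\widehat a)$ and choose $S$ as in \eqref{sandwich}. Then
$$\frac\delta2\,\mu^0(S)\leq\sum_{i\in S}\mu_i^0\ps b{\Pi_jk_i}=\ps{Bb}{P_j(\sigma^01_S)}\leq\sqrt{2\ell_\delta\,\mu^0(S)} .$$
Hence $\mu^0\{i:|\ps b{\Pi_jk_i}|>\delta\}\leq16\ell_\delta/\delta^2\leq CLw^2/\delta^4$. As $|\ps b{\Pi_jk_i}|\leq2w$, the left-hand side of \eqref{pilot} is at most
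$$N(w2^{-J})^4+\sum_\delta(2\delta)^4\,\frac{CLw^2}{\delta^4}\leq Cw^2L^2 .$$

\paragraph{Proof of \eqref{step}.}
Fix $\widehat a$, and let $\widehat\Theta$ be the set of parameters $a$ that satisfy \eqref{pilot}. By Lemma~\ref{loc} with $\mathcal D=\cG_1$, it is enough to show that $\Delta(\cP_1\otimes\cG_1,\cG_2)\leq CwL^3$ on $\widehat\Theta$. Set
$$\sigma=\sigma^0+B\widehat a,\qquad \widetilde u=2B(a-\widehat a),\qquad u=P_{J,1}\widetilde u .$$
Then $2\sqrt\mu=2\sigma+\widetilde u$ and $\sigma_i/\sigma_i^0\in[4/5,6/5]$. In the notation of Lemma~\ref{interp},
$$h_i^j=2\frac{\sigma_i^0}{\sigma_i}\ps{a-\widehat a}{\Pi_jk_i}.$$
The same formula holds for $h_i^{j,\zeta}$, with a contraction in place of $\Pi_j$. Together with \eqref{blocks} and \eqref{pilot}, this gives
$$|h_i^{j,\zeta}|\leq5w\leq1,\qquad\rho_j^2\leq\frac{2w^2}{\lambda_j}\leq1,\qquad\|P_ju\|^2\leq32\lambda_j,\qquad|h^j|_4^2\leq CwL .$$
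Lemma~\ref{interp} therefore yields
$$\Delta(\cP'_1\otimes\cG'_1,\cG'_2)\leq C(Jw+J^2wL)\leq CwL^3 .$$

It remains to compare these experiments with the original ones. We have $\|\widetilde u-u\|\leq6w$ by \eqref{blocks}. After centering and rescaling, \eqref{tv} shows that $\Delta(\cG_t,\cG'_t)\leq Cw$ for $t=1,2$. For the Poisson part,
$$\Delta(\cP_1,\cP'_1)\leq\max_{a\in\widehat\Theta}\big\|\sigma+\widetilde u/2-\sigma e^{h/2}\big\|\leq\max_{a\in\widehat\Theta}\Big(\tfrac12\|\widetilde u-u\|+C|h|_4^2\Big)\leq CJ^2wL .$$
This proves \eqref{step}.

\paragraph{Conclusion.}
Multiplying all the means by $t\leq1$ preserves \eqref{param} and does not increase $L$. So \eqref{step} gives $\Delta(\cG_{2t}\otimes\cP_t,\cG_{3t})\leq CwL^3$ for all $t\leq1$. Let $t_l=(2/3)^l$ and $\cE_l=\cG_{t_l}\otimes\cP_{1-t_l}$, so that $\cE_0=\cG_1$. Taking $t=t_l/3$ and using Lemma~\ref{loc}, we get $\Delta(\cE_l,\cE_{l+1})\leq CwL^3$.

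Choose $l\leq CL$ such that $t_lN\leq1$. Then $\|\sqrt{t_l\mu}-\sqrt{t_l\mu^0}\|\leq w$. By \eqref{tv}, both $\cG_{t_l}$ and $\cP_{t_l}$ are within $w$ of an experiment whose law does not depend on the parameter. Hence $\Delta(\cE_l,\cP_1)\leq2w$, and the triangle inequality gives $\Delta(\cG_1,\cP_1)\leq CwL^4$. \hfill$\square$

\subsection{Proof of Proposition \ref{lower}}
For the bound on $\gamma_2$, take $k_i=2we_i$ and $a=(\log\mu)/(2w)$.

Let the prior be uniform. The decision is a guess of $\mu$, and the reward is one if fewer than $k=\lceil n/2\rceil$ coordinates are wrong. In both experiments the posterior is a product measure, so it is optimal to guess each coordinate by maximum likelihood. The number of errors is then binomial with parameters $n$ and $(1-\mathrm{TV})/2$, where $\mathrm{TV}$ is the distance between the two possible laws of one coordinate.

For a Poisson variable $Y$ with mean one, $\E|Y-1|=2/e$. So $\mathrm{TV}=2\delta/e+O(\delta^2)$ in $\cP_1$, whereas $\mathrm{TV}=2\delta/\sqrt{2\pi}+O(\delta^2)$ in $\cG_1$. If $w$ is small enough, the two error probabilities differ by at least $\delta/50$, and both lie within $1/(4\sqrt n)$ of $1/2$. On that interval, the derivative in $x$ of $\mathbb P(\mathrm{Bin}(n,x)\geq k)$ is
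$$n\binom{n-1}{k-1}x^{k-1}(1-x)^{n-k}\geq c\sqrt n .$$
The two values thus differ by at least $c\delta\sqrt n=cw$. \hfill$\square$

\subsection{Proof of Theorem \ref{global}}
Constants may depend on $A$. We use the two-halves scheme of \cite{Nus}.

In $\cP_{1/2}$, let $\widehat g$ minimize over $g'\in\mathcal M$ the criterion $\sum_i\big(\frac\tau2e^{2g'(X_i)}-2Y_ie^{g'(X_i)}\big)$. Let $g$ be the true function, and let $g^*\in\mathcal M$ satisfy $\|g^*-g\|_n\leq\e$. Suppose that $r=\|g'-g\|_n\geq C_0\e$, with $C_0$ large. The difference between the criteria at $g'$ and $g^*$ is an affine function of the counts, with bounded coefficients. Its mean is
$$\frac N2\big(\|e^{g'}-e^g\|_n^2-\|e^{g^*}-e^g\|_n^2\big)\geq cNr^2,$$
and its variance is at most $CNr^2$. By Bernstein's inequality for Poisson variables, it is non-positive with probability at most $e^{-cNr^2}$. Enlarging $C_0$ if necessary, a union bound gives
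$$\mathbb P(\|\widehat g-g\|_n>C_0\e)\leq|\mathcal M|\,e^{-N\e^2}\leq1/N .$$
Least squares over $\mathcal M$ in $\cG_{1/2}$ satisfies the same bound, by the Gaussian tail inequality.

Let $w$ be the quantity in parentheses in the statement, and $\widehat\Theta=\{g\in\cC:\|g-\widehat g\|_n\leq C_0\e\}$. Theorem~\ref{main}, with $\mu_i^0=\frac\tau2e^{\widehat g(X_i)}$, shows that $\Delta(\cP_{1/2},\cG_{1/2})\leq CwL^4$ on $\widehat\Theta$. Lemma~\ref{loc} with $\mathcal D=\cP_{1/2}$ then bounds $\Delta(\cP_1,\cP_{1/2}\otimes\cG_{1/2})$ by $CwL^4+1/N$. With $\mathcal D=\cG_{1/2}$, it gives the same bound for $\Delta(\cP_{1/2}\otimes\cG_{1/2},\cG_1)$. \hfill$\square$

\subsection{Proofs of Corollaries \ref{cor:finite}, \ref{cor:hilbert} and \ref{cor:sobolev}}

\paragraph{Corollary \ref{cor:finite}.}
By a volume argument, $\cC$ contains an $\e$-net of size at most $(1+2A/\e)^p$. So $\e=C\sqrt{pL/N}$ is admissible. In the Hilbert space $(S,\|\cdot\|_n)$, evaluation at $X_i$ has norm at most $\sqrt{Kp}$. The $\gamma_2$ term of Theorem~\ref{global} is thus at most $C_0\e\sqrt{Kp}$.

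\paragraph{Corollary \ref{cor:hilbert}.}
Equip $\HH$ with the Hilbert norm $(\|h\|_\HH^2+\e^{-2}\|h\|_n^2)^{1/2}$. Evaluation at $X_i$ has norm at most $\omega(\e)$, and the differences $g-g_0$ appearing in Theorem~\ref{global} have norm at most $2+C_0$. This proves the first bound.

By Lemma~\ref{net} with $\eta=\e/2$, the ball $\cC$ contains an $\e$-net of log-cardinality at most $4A^2\e^{-2}\log(2n+1)$. Hence $C(L/N)^{1/4}$ is admissible.

Finally, let $\|h\|_\HH\leq1$ and $|h(X_i)|=z$. Then $|h|\geq z/2$ on the ball of radius $(z/2A)^{1/\alpha}$ around $X_i$, so $\|h\|_n^2\geq cz^{2+d/\alpha}$. Therefore $\omega(\e)\leq C\e^{2\alpha/(2\alpha+d)}$.

\paragraph{Corollary \ref{cor:sobolev}.}
(i) For $s>d/2$, a ball of $H^s$ has sup-norm entropy at most $C\e^{-d/s}$ \cite{BS}. So $\e=CN^{-s/(2s+d)}$ is admissible, and we may assume that $\e\leq1$. By Corollary~\ref{cor:hilbert}, it suffices to show that $\omega(\e)\leq C\e^{1-d/2s}$.

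Let $\eta=\e^{1/s}$, $\|h\|_{H^s}\leq A$ and $\|h\|_n\leq\e$, and fix a large constant $C_1$. If $\eta\leq C_1/m$, then $\|h\|_\infty\leq\sqrt n\,\e\leq C\eta^{-d/2}\e$. Otherwise, let $Q\subset[0,1]^d$ be a cube of side $\eta$ containing $X_i$. By the Bramble--Hilbert lemma \cite{DS}, $h$ is uniformly within $C\eta^{s-d/2}$ on $Q$ of a polynomial of degree less than $s$. The cube contains at least $cn\eta^d$ grid points. For $C_1$ large, the supremum on $Q$ of such a polynomial is at most $C$ times its quadratic mean over these points. In both cases,
$$|h(X_i)|\leq C(\eta^{s-d/2}+\eta^{-d/2}\e)=2C\e^{1-d/2s}.$$

(ii) Let $\psi$ be smooth, supported in $(-1/2,1/2)^d$, with $\psi(0)=1$. For $\delta=w/\sqrt n$ and any choice of signs, the function $\sum_i\log(1\pm\delta)\,\psi(m(\cdot-X_i))$ has $H^s$-norm at most $C\delta m^s\leq Cw$. It belongs to $\cC$ if $w$ is a small enough constant, and Proposition~\ref{lower} applies. \hfill$\square$

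\subsection{Proof of Corollary \ref{cor:density}}
As $s>d/2$, the functions $f$ are uniformly bounded above and below, and uniformly H\"older continuous. Take a regular grid whose size $n$ is a large enough power of $N$. Let $f_n$ be equal to $f(X_i)$ on the $i$th cube, so that $\|\sqrt{Nf}-\sqrt{Nf_n}\|_{\mathbb L_2}\leq C/N$. Replacing $f$ by $f_n$ changes the laws of the Poisson process and of \eqref{wn} by at most $C/N$ in total variation. After this change, the counts in the cubes and the integrals over the cubes are sufficient. They form the experiments \eqref{model} and \eqref{gauss} with $\tau=N/n$, and Corollary~\ref{cor:sobolev} gives the first claim.

For densities, we use Le Cam's argument on additional observations \cite{LC74}. Fix a decision problem, and let $V_k$ be its value for $k$ i.i.d.\ observations. The sequence $(V_k)$ is non-decreasing. The value for the Poisson process is $\E V_K$ with $K\sim\mathrm{Poisson}(N)$.

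Let $l=\lceil\sqrt N\log N\rceil$. The entropy bound above provides a density estimator, based on $N-l$ observations, whose squared Hellinger risk is at most $CN^{-2s/(2s+d)}$ \cite{YB}. Drawing $2l$ further observations from this estimator, we get
$$V_{N+l}-V_{N-l}\leq C\big(l\,N^{-2s/(2s+d)}\big)^{1/2},$$
which tends to zero because $s>d/2$. Since $\mathbb P(|K-N|>l)\to0$, it follows that $|\E V_K-V_N|\to0$ uniformly over decision problems. \hfill$\square$

\end{document}
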